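\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ent}{ent}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Unit equations and flags of flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The largest possible number of non-degenerate solutions of a linear equation in $n$ unknowns from a multiplicative group of fixed rank is shown to be $n^{\Theta(n)}$. The best previous upper bound was $\exp(O(n^5\log n))$. For $S$-units with $|S|=s$ we obtain the bound $(2ns)^{Cns}$, which is sharp up to the value of $C$ when $2\le s\le n^{O(1)}$. The proof attaches to each solution the matroid of its linear relations of small height, and compares two uses of the flags of flats of this matroid. For roots of unity, we show that the maximum lies between $n!$ and $(n!)^{2+o(1)}$.
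\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the number of ways in which elements of a multiplicative group can satisfy a prescribed linear dependence. Let $\FF$ be a field of characteristic zero, let $a_1,\dots,a_n\in\FF^*$, and consider the equation
\begin{equation}\label{unit-equation}
a_1x_1+\cdots+a_nx_n=1.
\end{equation}
A solution is {\it non-degenerate} if no nonempty subsum of the left side vanishes. The {\it rank} of an abelian group is the largest number of independent elements in it; thus the group of all roots of unity has rank $0$. For matroid terminology we refer to \cite{Oxley}, and for heights to \cite{BG}.

The first case of interest is the cyclotomic one. Martin and Reiner \cite{MR} studied the matroid of $\QQ$-linear dependences among the roots of unity of a given order; they identified its dual and bounded its number of bases. Each circuit of that matroid gives a non-degenerate solution in roots of unity of an equation \eqref{unit-equation} with rational coefficients. Mann \cite{Mann} bounded the orders of the roots in such a solution, and the refinement of Conway and Jones \cite{CJ} shows that there are at most $\exp(O(n^{3/2}\sqrt{\log n}))$ solutions. For arbitrary coefficients, Evertse \cite{Ev99} proved the bound $(n+1)^{3(n+1)^2}$, and a theorem of Mart\'\i nez \cite{Martinez} gives $\exp(O(n^2))$.

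For groups of positive rank, even finiteness rests on the Subspace Theorem. When the $x_i$ are $S$-units in a number field and $|S|=s$, Evertse \cite{Ev95} proved the bound $(2^{35}n^2)^{n^3s}$. Evertse, Schlickewei and Schmidt \cite{ESS} showed that the number of non-degenerate solutions in a subgroup of $(\FF^*)^n$ of rank $r$ is bounded in terms of $n$ and $r$ alone. The best bound in the literature, due to Amoroso and Viada \cite[Theorem 6.2]{AV}, is
$$
(8n)^{4n^4(n+r+1)}.
$$
Our main result makes all of these exponents linear in $n$.

\begin{theorem}\label{main-theorem}
There is an absolute constant $C$ such that the number of non-degenerate solutions of \eqref{unit-equation} is at most
\begin{itemize}
\item[(a)] $(2n)^{Cn(r+1)}$, when $(x_1,\dots,x_n)$ ranges over a subgroup of $(\FF^*)^n$ of rank at most $r$;
\item[(b)] $(2n)^{Cn(r+1)^2}$, when each $x_i$ ranges over a subgroup $\Gamma$ of $\FF^*$ of rank at most $r$;
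\item[(c)] $(2ns)^{Cns}$, when $\FF$ is a number field, $S$ is a set of $s$ places containing the archimedean ones, and each $x_i$ ranges over the $S$-units.
\end{itemize}
\end{theorem}

\noindent
Parts (b) and (c) do not follow from (a), since the rank of $\Gamma^n$ grows with $n$. In rank $0$ we can be more precise.

\begin{theorem}\label{roots-theorem}
Equation \eqref{unit-equation} has at most
$$
((n+1)!)^2\,(8\log(n+1))^{n-1}=(n!)^{2+o(1)}
$$
non-degenerate solutions in roots of unity.
\end{theorem}

Two familiar constructions give lower bounds (compare \cite[\S1]{ESS} and \cite[\S6]{BSSZ}). First, let $\zeta$ be a root of unity of prime order greater than $n$, and put $a_i=(\zeta+\cdots+\zeta^n)^{-1}$ for all $i$. Then the $n!$ rearrangements of $(\zeta,\dots,\zeta^n)$ are non-degenerate solutions.

Second, let $P$ be the product of the first $s-1$ primes, so that $\log P=O(s\log s)$, and let $m=\lceil\sqrt n\,\rceil$. There are $m^{n(s-1)}$ ordered $n$-tuples of positive divisors of $P^{m-1}$, and their sums take at most $nP^m$ values. Hence some equation $x_1+\cdots+x_n=b$ has at least $m^{n(s-1)}/(nP^m)$ solutions in these $S$-units, all non-degenerate because they are positive. Together with Theorem~\ref{main-theorem}, these examples determine the order of magnitude.

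\begin{corollary}\label{sharp-corollary}
For each fixed $r\ge0$, the largest possible number of non-degenerate solutions in case (a), and also in case (b), is $n^{\Theta(n)}$ as $n\to\infty$.

In case (c) it is $n^{\Theta(ns)}$, uniformly for $2\le s\le n^B$, for each fixed $B$.
\end{corollary}

Part (a) also applies to simple linear recurrences, for which the bound of \cite{AV} allows $\exp(O(n^5\log n))$ zeros.

\begin{corollary}\label{recurrence-corollary}
Let $a_i,\alpha_i\in\FF^*$, and assume that $\alpha_i/\alpha_j$ is not a root of unity for $i\ne j$. Then $a_1\alpha_1^m+\cdots+a_n\alpha_n^m$ vanishes for at most $2^n(2n)^{2Cn}$ integers $m$.
\end{corollary}

\noindent
Indeed, each zero has a minimal vanishing subsum. This is a non-degenerate solution in a cyclic group, and it determines $m$.

Theorem~\ref{main-theorem} is proved in Section~\ref{proof-section}. From \cite{ESS} we take the division into small and large solutions, the sorting of large solutions into narrow cones, and the induction through shorter equations. Our Diophantine input is the quantitative Subspace Theorem of Evertse and Ferretti \cite{EF}. The new ingredient is a matroid attached to each solution. The entropy of its flags of flats bounds the cost of locating the solution approximately, and the same entropy measures the saving in the induction once the solution has been located. Section~\ref{roots-section} treats small solutions, and in particular roots of unity, by an elementary argument with Gram matrices.

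\section{Proof of Theorem~\ref{main-theorem}}
\label{proof-section}

We begin with standard reductions. It is enough to bound every finite set of non-degenerate solutions. Adjoin to $\QQ$ the $a_i$ and the coordinates of these solutions, together with the inverses of these numbers, of all subsums, and of all nonzero differences of coordinates. By the Nullstellensatz, the resulting ring maps onto a number field $K$. The solutions remain distinct and non-degenerate, and the rank of the group generated by them, or by their coordinates, does not increase. So we work in $K$. In case (c) we take $K=\FF$ and write $\Gamma$ for the group of $S$-units.

We may assume that $n\ge2$. In case (b) we may also assume that $1\le r\le n$, since otherwise it suffices to apply (a) to $\Gamma^n$. The three cases are proved together, with the following parameters:
$$
\begin{array}{c|ccc}
 & q & \rho & D\\ \hline
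\text{(a)} & 10(n+1) & r+1 & q^{20}\\
\text{(b)} & 10(n+1) & r^2 & q^{20r}\\
\text{(c)} & 10(n+1)s & s & q^{20}
\end{array}
$$
Throughout, $2\le k\le n+1$, we write $[k]=\{1,\dots,k\}$, and all implied constants are absolute.

Normalize the absolute values of $K$ so that, for $v$ above $p$, the restriction of $|\cdot|_v$ to $\QQ$ is $|\cdot|_p^{[K_v:\QQ_p]/[K:\QQ]}$. Put $\lambda_v=\log|\cdot|_v$ and $\lambda=(\lambda_v)_v$. The product formula says that $\sum_v\lambda_v=0$ on $K^*$. Products, quotients and $\lambda_v$ act on vectors coordinatewise. For a real vector $\xi$, let $\osc\xi=\max_i\xi_i-\min_i\xi_i$. Define
$$
h(u)=\sum_v\max_i\lambda_v(u_i)\quad(0\ne u\in K^k),\qquad
\|y\|=\sum_v\osc\lambda_v(y)\quad(y\in(K^*)^k).
$$
Both are unchanged by scaling, and the product formula gives
\begin{equation}\label{norm-height}
h(y)\le\|y\|\le k\,h(y).
\end{equation}
Diameters of subsets of $(K^*)^k/K^*$ refer to the distance $\|y/y'\|$.

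We will use two well-known facts repeatedly. A nonzero vector of a subspace is {\it elementary} if its support is minimal, and the elementary vectors span the subspace.
\begin{itemize}
\item[(F1)] If $R\subset K^k$ is spanned by vectors of height at most $\tau$, then every elementary vector of $R$ or of $R^\perp$ has height at most $k(\tau+\log k)$.
\item[(F2)] A set of diameter at most $B\tau$ in a $d$-dimensional real seminormed space can be split into at most $(4B+1)^d$ sets of diameter at most $\tau$.
\end{itemize}
The first holds because, up to signs and a common factor, the nonzero entries of such a vector are maximal minors of a basis matrix of $R$. The second is the usual volume estimate.

From now on, a {\it solution of length $k$} means a point $y\in(K^*)^k/K^*$ with
$$
y_1+\cdots+y_k=0
$$
and no vanishing proper nonempty subsum. A finite set $Y$ of solutions is {\it admissible} if the quotients $y/y'$ of its members generate a group of rank at most $r$ in case (a), or have representatives in $\Gamma^k$ in cases (b) and (c). This condition on quotients survives deleting coordinates and multiplying coordinates by constants. Let $N(k)$ be the supremum of the sizes of admissible sets of solutions of length $k$. Passing from $x$ to $(a_1x_1,\dots,a_nx_n,-1)$, we see that it suffices to prove
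\begin{equation}\label{induction}
N(k)\le e^{A\beta(k)},\qquad\text{where}\quad \beta(k)=(k-1)\log(k-1)+(k-2)\log q
\end{equation}
and $A=C_0\rho$ for a large absolute constant $C_0\ge16$. This is clear for $k=2$. We therefore fix $k\ge3$ and assume \eqref{induction} for all smaller lengths.

\begin{lemma}\label{small-lemma}
An admissible set of diameter at most $D^2$ has at most $q^{O(\rho k)}$ elements.
\end{lemma}

\begin{proof}
The quotients of its members generate a group of rank $d\le r$, $rk$ or $sk$ in the three cases, so $d\log D\le20\rho k\log q$. By (F2), the set splits into $q^{O(\rho k)}$ sets of diameter at most $1/(64k^4)$. Each has $q^{O(k)}$ elements by Proposition~\ref{small-proposition} below, whose proof is independent of this section.
\end{proof}

We now introduce the matroid. For a solution $y$ and $\tau\ge0$, let
$$
R(y,\tau)=\operatorname{span}_K\Big\{u\in K^k\setminus\{0\}:\ \sum_iu_iy_i=0,\ h(u)\le\tau\Big\}.
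$$
This space contains $(1,\dots,1)$. Let $M(y,\tau)$ be the matroid on $[k]$ represented by the images of the standard basis vectors in $K^k/R(y,\tau)$. Its circuits are the supports of the elementary vectors of $R(y,\tau)$, and it has no loops. Denote its rank by $c(y,\tau)+1$, so that $0\le c(y,\tau)\le k-2$.

The {\it entropy} of a partition of $[k]$ into parts of sizes $n_1,n_2,\dots$ is $\sum_ln_l\log(k/n_l)$. A complete flag of flats
$$
\varnothing=F_0\subset F_1\subset\cdots\subset F_{c+1}=[k]
$$
of a loopless matroid $M$ partitions $[k]$ into its {\it layers} $F_l\setminus F_{l-1}$. Let $\ent M$ be the largest entropy of such a partition, and define the {\it weight}
$$
W(y,\tau)=c(y,\tau)\log q+\ent M(y,\tau).
$$
The first use of flags is to show that a solution of large weight has few neighbors.

\begin{lemma}\label{gain-lemma}
Let $Y$ be an admissible set of diameter at most $\tau$, and let $y^0\in Y$ satisfy $c(y^0,\tau)\ge1$. Then
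$$
|Y|\le\exp\Big(A\beta(k)-\frac A6\,W(y^0,\tau)\Big).
$$
\end{lemma}

\begin{proof}
Write $R=R(y^0,\tau)$ and $c=c(y^0,\tau)$, and fix a flag $(F_l)$ of entropy $E=\ent M(y^0,\tau)$. Since $K$ is infinite, for $1\le l\le c+1$ there is a vector $b^{(l)}\in R^\perp$ whose zero set is exactly $F_{l-1}$. We take $b^{(1)}=y^0$. Every $y\in Y$ has $y/y^0\in R$, and hence
\begin{equation}\label{relations}
\sum_ib^{(l)}_i\,y_i/y^0_i=0\qquad(1\le l\le c+1).
\end{equation}

We build a record of $y$ in stages $l=c+1,c,\dots,1$. At each moment $[k]$ is partitioned into {\it blocks}, initially singletons, and the record determines $y_i/y_j$ whenever $i,j$ lie in the same block. At stage $l$, collect the terms of the $l^{th}$ relation \eqref{relations} by blocks, and call a block {\it active} if its sum is nonzero. The record so far determines which blocks are active. Partition the active blocks into {\it clusters}, each a minimal collection with total sum zero.

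The block sums in a cluster $g$ of $k_g\ge2$ blocks form a solution of length $k_g$. Each block sum is a known nonzero multiple of a coordinate of $y$. So, given $g$ and the earlier record, this solution ranges over an admissible set. We record the partition and these solutions, and merge each cluster into one block.

The elements of $F_l\setminus F_{l-1}$ are untouched before stage $l$, and are active singletons at that stage. Thus every stage has a cluster. At the last stage there are at least two blocks and the relation is $\sum y_i=0$, so by non-degeneracy all blocks form a single cluster. The full record therefore determines $y$, and
$$
\sum_g(k_g-1)=k-1,
$$
the sum being over the clusters of all stages. There are at least $c+1\ge2$ of them, so $k_g<k$ for each $g$. Put
$$
p_g=\frac{k_g-1}{k-1},\qquad E'=(k-1)\sum_gp_g\log\frac1{p_g}.
$$
Then
\begin{equation}\label{saving}
\sum_g\beta(k_g)\le\beta(k)-E'-c\log q.
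\end{equation}

We claim that $E'\ge E/3$. Assign each element of $F_l\setminus F_{l-1}$ to its cluster at stage $l$, and let $\nu_g$ be the number of elements assigned to $g$. This partition of $[k]$ refines the layers, so the probability vector $(\nu_g/k)$ has Shannon entropy at least $E/k$. Also $\nu_g/k\le k_g/k\le2p_g$, so $(p_g)$ is the average of $(\nu_g/k)$ and another probability vector. Concavity of entropy gives $E'\ge(k-1)E/(2k)\ge E/3$.

To count the records, give each one the mass
$$
\prod_gp_g^{8(k_g-1)}e^{-A\beta(k_g)}.
$$
Consider the total factor contributed by the possible choices at one stage. By induction, a cluster $g$ admits at most $e^{A\beta(k_g)}$ solutions. A partition of the active blocks is determined by its clusters other than one largest cluster, and these have sizes $j\le k/2$. A cluster of size $j$ has $p_g^{8(j-1)}\le(j/k)^{4j}$. So the total factor is at most
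$$
\exp\Big(\sum_{2\le j\le k/2}\binom kj\Big(\frac jk\Big)^{4j}\Big)\le\exp\Big(\sum_{j\ge2}\Big(\frac e8\Big)^j\Big)<2.
$$
Hence all records together have mass at most $2^{c+1}\le q^c$. By \eqref{saving}, each has mass at least $\exp(-A\beta(k)+(A-8)E/3+Ac\log q)$. Since $A\ge16$, the lemma follows.
\end{proof}

The second use of flags is to describe the absolute values of a solution. For $\delta=0$, the next lemma is part of the description of the Bergman fan by Ardila and Klivans \cite{AK}.

\begin{lemma}\label{flag-lemma}
Let $M$ be a loopless matroid on $[k]$, let $\delta\ge0$, and let $\xi\in\RR^k$ satisfy
\begin{equation}\label{circuit-inequality}
\xi_i\le\max_{j\in Z\setminus\{i\}}\xi_j+\delta
\end{equation}
for every circuit $Z$ and every $i\in Z$. Then $M$ has a complete flag of flats such that $\xi$ has oscillation at most $\delta$ on each layer.
\end{lemma}

\begin{proof}
Choose $i_l\notin F_{l-1}$ with $\xi_{i_l}$ minimal, and let $F_l$ be the closure of $\{i_1,\dots,i_l\}$. Then $\xi_{i_1}\le\xi_{i_2}\le\cdots$. Any other $i\in F_l\setminus F_{l-1}$ lies in a circuit contained in $\{i,i_1,\dots,i_l\}$, so $\xi_{i_l}\le\xi_i\le\xi_{i_l}+\delta$.
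\end{proof}

It follows that solutions of small weight can be located cheaply.

\begin{lemma}\label{cover-lemma}
Let $\tau\ge D$ and $f\ge\log q$. Let $Y$ be an admissible set of diameter at most $D\tau$, with $W(y,\tau/D)\le f$ for all $y\in Y$.

Then $Y$ can be split into $e^{O(\rho f)}$ sets of diameter at most $\tau$.
\end{lemma}

\begin{proof}
Case (a) is immediate from (F2). For the other cases, fix $y^0\in Y$, scale all solutions so that $y_k=1$, and write $M(y)=M(y,\tau/D)$. Thus $y/y^0\in\Gamma^k$. We make two observations.

First, let $Z$ be a circuit of $M(y)$, with elementary vector $u$, and put
$$
e_v(y,Z)=\osc\big((\lambda_v(u_i))_{i\in Z}\big)+\max(0,\lambda_v(k)).
$$
The triangle inequality shows that $\lambda_v(y)$ satisfies \eqref{circuit-inequality} for $Z$ with $\delta=e_v(y,Z)$. By (F1) and \eqref{norm-height},
\begin{equation}\label{total-error}
\sum_ve_v(y,Z)\le k^2(\tau/D+\log k)+\log k\le\Delta,\qquad\text{where }\Delta=q^3\tau/D.
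\end{equation}

Second, put $c=\lfloor f/\log q\rfloor$. A multinomial coefficient is at most the exponential of the corresponding entropy. Hence there are at most $k^ce^f\le e^{2f}$ ordered partitions of $[k]$ with at most $c+1$ parts and entropy at most $f$. They include the partitions given by all complete flags of all the $M(y)$. Let $\Lambda\subset\RR^k$ be the set of differences of two vectors, each of which is constant on the parts of one such partition. Then $\Lambda$ is a union of at most $e^{4f}$ subspaces of dimension at most $2c+2$. Measuring distances in $\RR^k$ by $\osc$, we get the following from (F2).
\begin{itemize}
\item[$(*)$] For any $\delta>0$, the vectors of oscillation at most $q^{21}\delta$ that lie within $\delta$ of $\Lambda$ can be split into $e^{O(f)}$ sets of diameter at most $4\delta$.
\end{itemize}

\smallskip
{\it Case (c).} By \eqref{total-error} and Lemma~\ref{flag-lemma}, each vector $\lambda_v(y/y^0)$ lies within $2\Delta\le\tau/(4s)$ of $\Lambda$. Its oscillation is at most $D\tau$, and it vanishes for $v\notin S$. Applying $(*)$ with $\delta=\tau/(4s)$ at each $v\in S$ splits $Y$ into $e^{O(sf)}$ sets of diameter at most $\tau$.

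\smallskip
{\it Case (b).} We show that a subset $Y'\subset Y$ of diameter at most $\sigma$, where $\sigma\ge\tau$, splits into $e^{O(rf)}$ sets of diameter at most $\sigma/q$. Doing this $20r$ times proves the lemma. We may take $y^0\in Y'$.

Let $L$ be the real span of $\lambda(\Gamma)$, with the $\ell^1$-norm, so that $\dim L\le r$. Each place $v$ gives a coordinate functional $\varphi_v$ on $L$; let $\omega_v$ be its norm. By Auerbach's lemma, $L$ has a basis of unit vectors in which every unit vector has coefficients in $[-1,1]$. This gives $\sum_v\omega_v\le r$.

Put $\varepsilon=q^{-3}$. Using an $\varepsilon$-net of the dual unit sphere, divide the places with $\omega_v>0$ into at most $(3/\varepsilon)^r$ classes $P$, each with a functional $\varphi_P$ of norm $1$ that lies within $\varepsilon$ of $\varphi_v/\omega_v$ for all $v\in P$. Call $P$ {\it heavy} if $\sum_{v\in P}\omega_v\ge\varepsilon(\varepsilon/3)^r$. The sum of $\omega_v$ over all places outside the heavy classes is at most $\varepsilon$. For $y\in Y'$, define
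$$
g_P(y)=\big(\varphi_P(\lambda(y_i/y_i^0))\big)_{i\in[k]}\in\RR^k.
$$
Each $\lambda(y_i/y^0_i)$ has norm at most $\sigma$. So the entries of $g_P(y)$ lie in $[-\sigma,\sigma]$, and for $v\in P$ they differ by at most $\varepsilon\sigma$ from those of $\lambda_v(y/y^0)/\omega_v$.

We claim that if $P$ is heavy, then $g_P(y)$ lies within $6\varepsilon\sigma$ of $\Lambda$. By Lemma~\ref{flag-lemma}, it suffices to find $\xi\in\RR^k$ such that, with $\delta=3\varepsilon\sigma$, the vector $\xi$ satisfies all the inequalities \eqref{circuit-inequality} for $M(y^0)$, and $\xi+g_P(y)$ satisfies all those for $M(y)$. The set of $\xi$ satisfying any one of these inequalities is closed under adding constants and under coordinatewise maximum. The max-plus Helly theorem \cite{BH,GM} states that finitely many such subsets of $\RR^k$ have a common point if every $k+1$ or fewer of them do.

So consider at most $k+1$ of the inequalities, and let $e_v$ be the sum of the errors $e_v(y^0,Z)$ or $e_v(y,Z)$ belonging to them. By \eqref{total-error},
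$$
\sum_ve_v\le(k+1)\Delta\le q^{4-20r}\sigma\le\varepsilon\sigma\sum_{v\in P}\omega_v.
$$
Hence some $v\in P$ has $e_v\le\varepsilon\sigma\omega_v$, and then $\xi=\lambda_v(y^0)/\omega_v$ satisfies the chosen inequalities. This proves the claim.

Among the $\varphi_P$ with $P$ heavy, choose a basis of their span whose determinant has maximal absolute value. It has at most $r$ members, and by Cramer's rule every heavy $\varphi_P$ is a combination of them with coefficients in $[-1,1]$. Apply $(*)$ with $\delta=6\varepsilon\sigma$ to $g_P(y)$ for each member of this basis. This splits $Y'$ into $e^{O(rf)}$ sets.

Let $y,y'$ lie in the same set. The last entries of $g_P(y)$ and $g_P(y')$ vanish, so for every heavy $P$ the entries of $g_P(y)-g_P(y')$ are at most $24r\varepsilon\sigma$ in absolute value. Thus $|\lambda_v(y_i/y_i')|$ is at most $25r\varepsilon\sigma\omega_v$ when $v$ is in a heavy class, and at most $\sigma\omega_v$ otherwise. Since $r\le q/10$, we obtain $\|y/y'\|\le2(25r^2+1)\varepsilon\sigma\le\sigma/q$.
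\end{proof}

It remains to control the size of a solution. For this we quote the following form of the Subspace Theorem.

\begin{theorem}[Evertse and Ferretti {\cite[Theorem 1.1]{EF}}]\label{EF-theorem}
Let $d\ge2$ and $0<\delta\le1$. For each place $v$, let $L_{1v},\dots,L_{dv}$ be $d$ of the forms $X_1,\dots,X_d$, $X_1+\cdots+X_d$, and let $\gamma_{1v},\dots,\gamma_{dv}$ be real numbers with sum zero. Assume that $L_{iv}=X_i$ and $\gamma_{iv}=0$ for all but finitely many $v$, and that $\sum_v\max_i\gamma_{iv}\le1$.

Then the vectors $z\in K^d$ that satisfy
$$
\sum_v\max_i\big(\lambda_v(L_{iv}(z))-T\gamma_{iv}\big)\le-\delta T
$$
for some $T\ge\delta^{-1}\log d$ lie in a union of at most $10^6\,4^d\,d^{10}\delta^{-3}(\log(6d/\delta))^2$ proper subspaces.
\end{theorem}

We will apply it only to circuits of $M(y,\tau)$, so that the factor $4^d$ is exponential in $c(y,\tau)$ rather than in $k$. Call a solution {\it large} if $\|y\|\ge D^2/2$. For a large solution, let $t(y)$ be the power of $2$ with $2\|y\|\le t(y)<4\|y\|$.

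\begin{lemma}\label{scale-lemma}
Every large solution has $c(y,\tau)\ge1$ for all $\tau\le t(y)/D$.

If $c\ge1$ and $Y$ is an admissible set of large solutions with $c(y,t(y)/D)\le c$, then $t(y)$ takes at most $q^{O(\rho c)}$ values on $Y$.
\end{lemma}

\begin{proof}
Put $\eta=q^{-5}$, $H=\|y\|$ and $R=R(y,t(y)/D)$. By (F1), the elementary vectors of $R$ and $R^\perp$ have height at most $\eta H$. Since $h(y)\ge H/k$, the space $R^\perp$ is not spanned by $y$. This proves the first assertion.

We next attach a short relation to each $y\in Y$. Join $i,i'\in[k]$ by an edge when $\|(y_i,y_{i'})\|<H/k$. This graph is disconnected, since otherwise summing over a spanning tree would give $\|y\|<H$. Fix a component $J$, and call $u\in K^k$ {\it crossing} for $y$ if
$$
\sum_{i\in[k]}u_iy_i=0,\qquad\sum_{i\in J}u_iy_i\ne0.
$$
By non-degeneracy $(1,\dots,1)$ is crossing. Hence so is some elementary vector of $R$, and this vector has at most $c+2$ nonzero entries.

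Let $j$ be least such that there is a crossing $u$ with at most $j$ nonzero entries and
\begin{equation}\label{threshold}
h(u)\le(k+1-j)\eta H.
\end{equation}
Fix such a $u$, and let $I$ be its support. Then $|I|=j\le c+2$. Since $I$ meets both $J$ and its complement, the vector $y_I=(y_i)_{i\in I}$ has $T:=\|y_I\|\ge H/k$. Therefore $h(u)\le T/(4k^2)$. Also $j\ge3$, since $j=2$ would give $T=2h(u)$. Put $z=(u_iy_i)_{i\in I}$, so that $\sum z_i=0$ and $h(z)\le2H$.

Sort the members of $Y$ by the set $I$, which has $q^{O(c)}$ possible values. For fixed $I$, the vectors $\lambda(y_I)/\|y_I\|$ lie in a space of dimension at most $\rho j+1$ with the seminorm $\sum_v\osc$. By (F2), we may sort them into $q^{O(\rho c)}$ cells of diameter at most $1/(4k^2)$. Fix a cell and a member $y^*$ of it, and put $b_{iv}=\lambda_v(y_i^*)/\|y^*_I\|$. By the product formula, every $y$ in the cell satisfies
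\begin{equation}\label{twisted}
\sum_v\max_{i\in I}\big(\lambda_v(z_i)-Tb_{iv}\big)\le h(u)+\frac T{4k^2}\le\frac T{2k^2}.
\end{equation}

Identify the hyperplane $\sum z_i=0$ with $K^{j-1}$ by dropping the last coordinate. At each $v$, discard an index $i$ maximizing $b_{iv}$, taking the last such index. Up to sign, the remaining coordinates are forms allowed in Theorem~\ref{EF-theorem}. Let $\bar b_v$ be the mean of the remaining $b_{iv}$, and put $\gamma_{iv}=b_{iv}-\bar b_v$. Then $\sum_v\max_i\gamma_{iv}\le1$, and by \eqref{norm-height},
$$
\sum_v\bar b_v=-\frac{h(y_I^*)}{(j-1)\|y_I^*\|}\le-\frac1{k^2}.
$$
So \eqref{twisted} implies the inequality of Theorem~\ref{EF-theorem} with $\delta=1/(2k^2)$. The required lower bound on $T$ holds because $y$ is large. Thus the vectors $z$ from this cell lie in $q^{O(c)}$ subspaces of dimension at most $j-2$. Sorting by these subspaces as well, we have split $Y$ into $q^{O(\rho c)}$ classes.

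Suppose that one class contains $j-1$ solutions whose norms $H_l$ satisfy $H_{l+1}\ge q^6H_l$. Their vectors $z$ are dependent, so one of them, say the $l^{th}$, lies in the span of the earlier ones. Write $y,u,z$ for the data of this solution. The orthogonal complement of that span in $K^I$ has dimension at least $2$, so it has an elementary vector $w$ whose entries are not all equal. By (F1),
$$
h(w)+\log2\le k(2H_{l-1}+\log k)+\log2\le\eta H_l.
$$
For $a\in I$, let $u^{(a)}$ have entries $(w_i-w_a)u_i$ for $i\in I$, and $0$ elsewhere. Then $\sum u^{(a)}_iy_i=0$, the vector $u^{(a)}$ has at most $j-1$ nonzero entries, and it satisfies \eqref{threshold} with $j-1$ in place of $j$. If $w_a\ne w_{a'}$, then $u^{(a)}-u^{(a')}$ is a nonzero multiple of $u$, so one of these two vectors is crossing for $y$. This contradicts the minimality of $j$.

Consequently the norms in each class lie in fewer than $k$ intervals of the form $[H,q^6H)$, and these account for $O(k\log q)$ values of $t(y)$.
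\end{proof}

\vskip .1in
\noindent{\it Proof of Theorem~\ref{main-theorem}.}
We complete the induction \eqref{induction}. Let $Y$ be an admissible set of solutions of length $k$. Its members that are not large form a set of diameter at most $D^2$, so by Lemma~\ref{small-lemma} there are $q^{O(\rho k)}$ of them.

For a large $y\in Y$, put $\tau_l=t(y)D^{-l}$, and for $l\ge1$ put $f_l=\lceil W(y,\tau_l)\rceil$. By Lemma~\ref{scale-lemma} and the definition of $W$,
$$
3<\log q\le f_l\le2k\log q.
$$
Let $\ell\ge1$ be the least index such that $\tau_{\ell+1}<1$ or $f_{\ell+1}\le2f_\ell$, and put $f=f_\ell$. The sequence $f_1,\dots,f_\ell$ more than doubles at each step, so its sum is at most $2f$.

Call $(t(y),f_1,\dots,f_\ell)$ the {\it type} of $y$. Given $f$, there are at most $2^f$ choices for the sequence. Since $c(y,\tau_1)\le f/\log q$, Lemma~\ref{scale-lemma} leaves $e^{O(\rho f)}$ choices for $t(y)$. So there are $e^{O(\rho f)}$ types with a given $f$. The solutions of one type form a set of diameter at most $\tau_0$, which we count in one of two ways.

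Suppose first that $\tau_{\ell+1}\ge1$. Then all solutions of the type have $f_{\ell+1}\le2f$. Applying Lemma~\ref{cover-lemma} successively with $\tau=\tau_1,\dots,\tau_\ell$ splits them into $e^{O(\rho f)}$ sets of diameter at most $\tau_\ell$. Since $W(y,\tau_\ell)\ge f/2$, Lemma~\ref{gain-lemma} bounds the size of each set by $e^{A\beta(k)-Af/12}$. All such types together contribute at most
$$
e^{A\beta(k)}\sum_{f\ge1}e^{O(\rho f)-Af/12}\le\tfrac12e^{A\beta(k)},
$$
provided that the absolute constant $C_0=A/\rho$ is large enough.

Suppose now that $\tau_{\ell+1}<1$. We have $\tau_\ell\ge1$, so Lemma~\ref{cover-lemma} applies with $\tau=\tau_1,\dots,\tau_{\ell-1}$. It splits the solutions of the type into $e^{O(\rho f)}$ sets of diameter at most $\tau_{\ell-1}<D^2$. By Lemma~\ref{small-lemma} and the bound $f\le2k\log q$, all such types together contribute $q^{O(\rho k)}$.

Finally, $\beta(k)\ge(k/3)\log q$. So for large $C_0$, the two contributions of size $q^{O(\rho k)}$ add up to at most $\frac12e^{A\beta(k)}$. This proves \eqref{induction}. Taking $k=n+1$ gives the bound $q^{2C_0\rho(n+1)}$, which has the asserted form in each of the three cases.
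\qed
\vskip .1in

Two remarks indicate what the argument leaves open.

\begin{remark}
We have not shown that the dependence on $r$ is optimal. In case (b), Bloom, Sawin, Schildkraut and Zhelezov \cite[\S6]{BSSZ} construct equations with $\exp(\Omega(nr\log n))$ non-degenerate solutions, for all large $n$ and infinitely many $r$. Our second factor of $r$ arises because a heavy class of places may carry only a fraction $q^{-O(r)}$ of the height, which forces the large ratio $D$ between consecutive scales.
\end{remark}

\begin{remark}
Over a function field, Evertse and Zannier \cite{EZ} show that the non-degenerate solutions fall into $(2n)^{O(r+1)}$ classes modulo constants, where $r$ is the rank modulo constants. This suggests that the bound in case (a) might be improved to $(2n)^{C(n+r)}$, which would contain all three parts of Theorem~\ref{main-theorem}.
\end{remark}

\section{The case of roots of unity}
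\label{roots-section}

In this section we bound sets of solutions of small diameter, with no hypothesis on rank. We keep the definitions of $\|\cdot\|$ and of a solution of length $k$, but use none of the lemmas above.

The idea is that a linear relation makes the Gram matrix of the coordinates singular under every complex embedding, so that some ratio of two coordinates fails to be equidistributed on the unit circle. For numbers of small height, this can happen only if a value is repeated often. For this last step we use the energy argument familiar from the equidistribution of small points \cite{Bilu,FRL}.

\begin{lemma}\label{popular-lemma}
Let $k\ge3$, and let $Y$ be a nonempty finite set of solutions of length $k$, of diameter at most $1/(64k^4)$.

Then there are $i\ne j$ such that $y_i/y_j$ takes the same value for at least $|Y|/(8k^2\log k)$ members of $Y$.
\end{lemma}

\begin{proof}
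Put $\eta=1/(8k^2)$, so that the diameter is at most $\eta^2$. Fix $y^0\in Y$. Choose $y,y'\in Y$ and an embedding $\sigma:K\to\CC$ independently and uniformly at random. Put $x=\sigma(y/y^0)$ and $\theta_i=x_i/|x_i|$, and let $\Omega$ be the oscillation of $(\log|x_i|)_i$. Then $\EE_\sigma\,\Omega\le\eta^2$.

Let $\alpha$ be $\sigma(y^0)$, rescaled to have Euclidean length $1$. Since $\sum\alpha_ix_i=0$, the Cauchy--Schwarz inequality gives
$$
\Big|\sum_i\alpha_i\theta_i\Big|^2=\Big|\sum_i\alpha_i\theta_i\Big(1-\frac{|x_i|}{\max_j|x_j|}\Big)\Big|^2\le k(1-e^{-\Omega})^2\le k\Omega.
$$
On the other hand, with $G_{ij}=\EE_y\,\theta_i\bar\theta_j$,
$$
\EE_y\Big|\sum_i\alpha_i\theta_i\Big|^2=1+\sum_{i\ne j}\alpha_i\bar\alpha_jG_{ij}\ge1-\Big(\sum_{i\ne j}|G_{ij}|^2\Big)^{1/2}.
$$
Averaging over $\sigma$, we find that $\EE_\sigma\sum_{i\ne j}|G_{ij}|^2\ge(1-k\eta^2)^2\ge0.99$. Fix $i\ne j$ with $\EE_\sigma|G_{ij}|^2\ge0.99/k^2$.

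Let $w=(y_i/y_j)/(y_i'/y_j')$, so that $\sum_v|\lambda_v(w)|\le\eta^2$. Put $\theta=\sigma w/|\sigma w|$ and $\kappa=1-\eta$. Expanding the logarithm,
\begin{equation}\label{energy-lower}
\EE\,\log\frac1{|1-\kappa\theta|}=\sum_{m\ge1}\frac{\kappa^m}m\,\EE_\sigma\big|\EE_y(\theta_i\bar\theta_j)^m\big|^2\ge\frac{0.99\,\kappa}{k^2}\ge7\eta.
\end{equation}

We now bound the left side from above. Fix $y,y'$ with $w\ne1$, and let $b=\min(|\sigma w|,|\sigma w|^{-1})$. Then $|1-b\theta|=|1-\sigma w|/\max(1,|\sigma w|)$. At a non-archimedean place we have $|1-w|_v\le\max(1,|w|_v)$, so the product formula for $1-w$ gives
$$
\EE_\sigma\log|1-b\theta|\ge-\sum_v\max(0,\lambda_v(w))\ge-\eta^2.
$$
From the identity $|1-\kappa\theta|^2=\eta^2+\kappa|1-\theta|^2$ we get
$$
|1-b\theta|\le|1-\theta|+(1-b)\le|1-\kappa\theta|\Big(1+\eta+\frac{\log(1/b)}\eta\Big).
$$
Since $\EE_\sigma\log(1/b)\le\eta^2$, it follows that
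$$
\EE_\sigma\log\frac1{|1-\kappa\theta|}\le\eta^2+2\eta\le3\eta.
$$

When $w=1$, the same average equals $\log(1/\eta)\le4\log k$. Comparing with \eqref{energy-lower}, we see that $w=1$ with probability at least $\eta/\log k$. This probability is at most the frequency of the most common value of $y_i/y_j$.
\end{proof}

\begin{proposition}\label{small-proposition}
A finite set of solutions of length $k\ge2$ and of diameter at most $1/(64k^4)$ has at most $(k!)^2(8\log k)^{k-2}$ elements.
\end{proposition}

\begin{proof}
There is only one solution of length $2$. For $k\ge3$, pass to the subset given by Lemma~\ref{popular-lemma}, and replace the coordinates $y_i,y_j$ by their sum, which is a fixed nonzero multiple of $y_j$. This maps the subset injectively to a set of solutions of length $k-1$, without increasing its diameter. The bound follows by induction.
\end{proof}

\vskip .1in
\noindent{\it Proof of Theorem~\ref{roots-theorem}.}
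The specialization at the beginning of Section~\ref{proof-section} sends roots of unity to roots of unity. Hence any finite set of non-degenerate solutions of \eqref{unit-equation} in roots of unity gives equally many solutions of length $n+1$, forming a set of diameter $0$. Now apply Proposition~\ref{small-proposition}.
\qed
\vskip .1in

We know of no equations with substantially more than $n!$ solutions in roots of unity, apart from a factor exponential in $n$. It would be interesting to decide whether the exponent $2$ in Theorem~\ref{roots-theorem} can be replaced by $1$.

\end{document}
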